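\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=0.9in]{geometry}
\parskip\medskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{Gaussian fluctuations and dipolar correlations\\ in the dimer model in $\Z^d$, $d>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the flux of the dimer model in $\Z^d$, $d>2$, converges to divergence-free white noise. In particular, dimer-dimer correlations have a rotation invariant dipolar scaling limit. For $d=3$ this is the Coulomb phase which Huse, Krauth, Moessner and Sondhi conjectured for the cubic lattice. The result holds in every infinite volume state obtained by sending the monomer activity to zero. The proof is not perturbative. We show that every long arc of the double dimer model, however atypical, can be reconnected with many different infinite paths at no cost. This makes the paths comparable to a reversible walk on each scale, with errors which are summable over the scales.
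\end{abstract}

\section{Introduction}

The dimer model is the uniform measure on the perfect matchings of a graph. On a bipartite lattice a perfect matching defines a divergence-free flow, its \emph{flux}, and the large scale behaviour of the model is expected to be that of this flow. In two dimensions the flux is the rotated gradient of a height function. Kenyon \cite{Kenyon} used the Pfaffian structure of the model to show that the height function converges to the Gaussian free field, and Giuliani, Mastropietro and Toninelli \cite{GMT} extended this to small perturbations.

In three dimensions there is no height function and no Pfaffian structure. Huse, Krauth, Moessner and Sondhi \cite{Huse} conjectured that dimers on the cubic lattice are in a \emph{Coulomb phase}. This means that the coarse-grained flux $B$ has weight $\exp(-\frac K2\int|B|^2)$, subject only to $\operatorname{div}B=0$. They deduced that
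\begin{equation}\label{eq:huse}
\langle B_i(x)B_j(0)\rangle\approx\frac1{4\pi K}\,\frac{3x_ix_j-|x|^2\delta_{ij}}{|x|^5},
\end{equation}
and confirmed this by simulations.

Few rigorous results point towards this picture. Taggi \cite{Taggi} proved by reflection positivity that monomer correlations do not decay when $d>2$; see also Salmhofer and Seiler \cite{SS} for $d\ge4$. Quitmann and Taggi \cite{QT} deduced that the double dimer model has macroscopic loops, and Klippel, Taggi and Wu \cite{KTW} treated general edge weights. Chandgotia, Sheffield and Wolfram \cite{CSW} proved a large deviation principle for the flux in $\Z^3$. These works establish long-range order and a law of large numbers, but do not identify the fluctuations. The infrared bound cannot do so by itself, since it has no matching lower bound and carries no information on rotation invariance.

Our Theorem \ref{thm:main} states that the fluctuations of the flux are those conjectured in \cite{Huse}, in every dimension $d>2$. Theorem \ref{thm:dipole} gives \eqref{eq:huse} in the sense of distributions. We work in the infinite volume states selected by a vanishing monomer activity. We do not identify these states with limits of the uniform measure on tori, and we do not prove \eqref{eq:huse} pointwise.

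The proof starts from the long-range order of \cite{Taggi} and uses several classical ideas. Switching of double dimer paths goes back at least to \cite{KRS,vdB}. Our large deviation estimates are a form of Gaussian domination \cite{FSS,DLS}, and we use them like the capacity bounds for random interlacements \cite{Szn}. The counting arguments are in the spirit of Kesten's pattern theorem \cite{Kesten}. The analysis of paths uses the forward-backward martingales of Lyons and Zheng \cite{LZ}, a martingale approximation as in \cite{KV}, and an indistinguishability argument as in \cite{LS}. The main new ingredient is Theorem \ref{thm:key}, which lets us apply these reversible methods to paths that are far from Markovian.

\section{Definitions and main results}

Fix $d>2$. We call the even vertices of $\Z^d$ black and the odd ones white. Let $\T_L$ be the torus of even side $L$. A \emph{monomer} of a matching $M$ is a vertex which $M$ does not cover. For $\rho>0$, let $\mu_{L,\rho}$ be the probability measure on matchings of $\T_L$ with weight $\rho$ per monomer.

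As $L\to\infty$ these measures converge to a measure $\mu_\rho$, which has exponentially decaying correlations \cite{HL,vdB,Q}. A \emph{close-packed state} is a weak limit $\mu$ of $\mu_\rho$ along a sequence $\rho\to0$. Such states exist by compactness. They are Gibbs measures for uniform dimer covers of $\Z^d$, and they are invariant under all lattice automorphisms.

For $f\in C_c^\infty(\R^d,\R^d)$ and $R\ge1$ we define the rescaled flux
\[
B_R(f):=R^{-d/2}\sum_{\{b,w\}}\Big(\one_{\{b,w\}\in M}-\frac1{2d}\Big)\int_b^wf(x/R)\cdot dx ,
\]
where the sum is over edges, $b$ is black and $w$ is white. Let $\Pi$ be the orthogonal projection of $L^2(\R^d,\R^d)$ onto the divergence-free fields.

\begin{theorem}\label{thm:main}
Suppose that $d>2$ and let $\mu$ be a close-packed state. There exists $\kappa\in(0,\infty)$ such that, for every $f\in C_c^\infty(\R^d,\R^d)$, the variable $B_R(f)$ converges in law as $R\to\infty$ to a centred Gaussian variable of variance $\kappa\|\Pi f\|_2^2$. Moreover, $\mu(B_R(f)^2)\to\kappa\|\Pi f\|_2^2$.
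\end{theorem}

By linearity, the convergence holds jointly for finitely many test functions. Let $s_d$ be the area of the unit sphere in $\R^d$.

\begin{theorem}\label{thm:dipole}
Under the same assumptions, if $f$ and $g$ have disjoint supports, then
\[
\lim_{R\to\infty}\mu\big(B_R(f)B_R(g)\big)=\frac\kappa{s_d}\sum_{i,j}\iint f_i(y+x)\,g_j(y)\,\frac{d\,x_ix_j-|x|^2\delta_{ij}}{|x|^{d+2}}\,dx\,dy .
\]
\end{theorem}

\section{Proof description}

Let $M^1,M^2$ be independent samples and let $\omega=M^1+M^2$, a multigraph with degrees at most two. By a \emph{component} of $\omega$ we always mean a loop or a path of single edges, so double edges and isolated vertices are not counted. An \emph{arc} is a finite path contained in a component. A \emph{splitting} of $\omega$ is an ordered pair of matchings with sum $\omega$. Each component can be split in two ways.

The difference of the fluxes of $M^1$ and $M^2$ is a sum of line integrals along the components, with independent signs. We must therefore understand the sum of the squares of these integrals. It is not enough to understand typical paths, since a vanishing density of unusually straight paths could carry a positive fraction of the variance. For this reason the first part of the proof controls all arcs at once.

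\subsection{Description of part I: junctions}

We write only the first three coordinates of a vertex when the others vanish. Let $K_0=[0,3]\times[-1,1]\times[0,1]$, with \emph{ports}
\[
p_1=(0,0,0),\quad p_2=(1,0,0),\quad p_3=(1,1,0),\quad p_4=(0,1,0).
\]
We define three \emph{states} of $K_0$, one for each pairing of the ports by two \emph{strands}.
\begin{itemize}
\item In state 1 the strands are the edges $p_1p_2$ and $p_3p_4$. In state 2 they are $p_1p_4$ and $p_2p_3$. In both, the other vertices are covered by double edges parallel to $\boldsymbol e_1$.
\item In state 3 the strands are
\begin{gather*}
p_2,\ (1,0,1),\ (0,0,1),\ (0,1,1),\ p_4,\\
p_1,\ (0,-1,0),\ (1,-1,0),\ (2,-1,0),\ (2,0,0),\ (2,1,0),\ p_3 .
\end{gather*}
The double edges are $(0,-1,1)(1,-1,1)$, $(2,-1,1)(2,0,1)$, $(1,1,1)(2,1,1)$ and $(3,y,0)(3,y,1)$ for $|y|\le1$.
\end{itemize}
A \emph{placement} is an automorphism of $\Z^d$, viewed as a copy of $K_0$ with its coordinates. Independently of $\omega$, mark each placement with probability $\frac12$. A placement is \emph{active} if it is the only marked one within distance $20$. A \emph{junction} is an active placement on which $\omega$ is in one of the three states. To \emph{flip} a junction is to change its state. A junction is \emph{proper} if its strands lie on two different infinite paths.

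Let $\Lambda_r=[-r,r]^d\cap\Z^d$. Lattice distances are in the supremum norm. A quantity is \emph{negligible} if it is $O(n^{-k})$ for every $k$.

\begin{theorem}\label{thm:key}
Let $\P$ be the joint law of the marks and of two independent samples of a close-packed state. There exists $\alpha\in(0,\frac12)$ such that the following hold.
\begin{enumerate}
\item[(i)] $\P$ is ergodic, infinite paths exist, and $\E\sum_\gamma|\gamma\cap\Lambda_R|^2\le CR^{d+2}$, where the sum is over components.
\item[(ii)] Outside an event of negligible probability, for every arc $I$ of $n$ vertices starting at the origin and every component $\eta$, at most $n^{1-\alpha}$ vertices of $\eta\setminus I$ are within distance $n^\alpha$ of $I$.
\item[(iii)] Outside an event of negligible probability, every such arc passes through a junction whose other strand is on an infinite path not containing $I$.
\item[(iv)] On the event that a given placement is a proper junction, permuting its three states preserves the law of $\omega$ and the marks. Any degree-preserving change of $s$ given edges multiplies probabilities by at most $C^s$. Given $\omega$, the components are split independently and uniformly.
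\end{enumerate}
\end{theorem}

The difficulty is that a dimer cover leaves no free space, so that a local change near one path disturbs others. We use the following fact. Conditionally on some components, the two matchings are independent and identically distributed on the remaining vertices. They therefore agree on any small set with a probability which is not too small, and then no other component is in the way.

With this we first show that every arc contains many \emph{hairpins}, straight U-turns which stick out into a region avoided by the rest of the arc. Gaussian domination shows that other paths pass near most hairpins. We can then cut the arc at a hairpin and attach it to such a path. Counting the ways of doing this gives (ii) and (iii).

\subsection{Description of part II: comparison with a reversible walk}

Consider a walk which follows a path and, at each proper junction, changes path with a small probability. By (ii) and (iv), its law over $n$ steps equals the law of the path itself up to a relative error $n^{-\theta}$. By (iii), it forgets its direction of travel, so it is reversible up to a similar error. For a reversible walk the variance per unit time of a line integral does not increase with time. Since the errors are summable over the scales, we obtain a sharp upper bound on the variance of the flux. An invariance principle gives the matching lower bound, in probability, for divergence-free test functions.

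Constants $c,C>0$ may change from line to line. We omit integer parts where they play no role.

\section{Junctions along every arc}\label{sec:geometry}

In this section $\P$ is $\mu_{L,\rho}\otimes\mu_{L,\rho}$ together with the marks, until we pass to the limit at the very end. We take $n$ large, then $\rho$ small depending on $n$, then $L$ large depending on both. Components which are paths are called \emph{open paths}.

\subsection{Paths with prescribed ends}

Let $Z(A)$ be the partition function of $\T_L\setminus A$, and $Z=Z(\emptyset)$. We have
\begin{equation}\label{eq:weight}
\P(\omega)=Z^{-2}\,2^{\#\text{components}}\,\rho^{\sum_x(2-\deg x)} .
\end{equation}
For $A\subset\T_L$ let $W_A$ be $\rho^{-|A|}\P$ restricted to the event that every vertex of $A$ has degree one. Let $\Gamma$ be a collection of disjoint paths and loops whose ends include $A$. We write $W_A(\Gamma)$ for the weight of the event that the members of $\Gamma$ are components. Then
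\begin{equation}\label{eq:square}
W_A(\Gamma)=2^{\#\Gamma}\rho^{\#\{\text{ends outside }A\}}\,Z(\Gamma)^2/Z^2 .
\end{equation}
A \emph{system} consists of one or two disjoint paths, of any length, with ends in $\Lambda_{10n}$. Its weight is $W_A(\Gamma)$, where $A$ is its set of ends.

\begin{lemma}\label{lem:arcs}
Let $\mathcal E$ be a set of systems whose paths have at least three edges. Let $\mathcal E'$ consist of the systems obtained from them by deleting at most one vertex at each end. The probability that some member of $\mathcal E$ consists of arcs of $\omega$ is at most $C$ times the total weight of $\mathcal E'$.
\end{lemma}
\begin{proof}
Fix $\Gamma\in\mathcal E$ and a splitting of its edges. The edges given to $M^j$ cover a system $\Gamma^j\in\mathcal E'$. The probability of this splitting is $Z(\Gamma^1)Z(\Gamma^2)/Z^2\le(Z(\Gamma^1)^2+Z(\Gamma^2)^2)/Z^2$.
\end{proof}

Given a splitting, orient the edges of $M^1$ from white to black and those of $M^2$ from black to white. Every component is then consistently oriented. A \emph{source} is a vertex of degree one whose edge is outgoing. \emph{No path joins two sources.} If we remove an edge from a path, we can split what remains so that both its ends are sources. The same holds for a loop if we also remove a second, distant edge.

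\begin{lemma}\label{lem:open}
The probability that a given edge lies on an open path is at least $c$, uniformly in small $\rho$ and in $L\ge L_0(\rho)$.
\end{lemma}
\begin{proof}
Removing the edge and splitting as above shows that this probability is $2m(\rho)^2$, where $m(\rho)=Z(\{o\})/Z$. In particular $m\le1$.

Write $Z[z]$ for the partition function with activity $z_x$ at $x$. The measure is reflection positive for reflections through edges, so the chessboard estimate \cite{FL} gives $Z[\rho\one_U]/Z[0]\le(Z[\rho]/Z[0])^{|U|/L^d}$. By \cite[Theorem 2.1]{Taggi}, the number of dimer covers of $\T_L\setminus\{o,x\}$, averaged over odd $x$, is at least $cZ[0]$ for large $L$. Averaging over sets $U$ of size $\lfloor1/\rho\rfloor$, the left side of the chessboard estimate is therefore at least $1+c$. Hence
\[
\int_0^\rho m(t)\,dt=L^{-d}\log\big(Z[\rho]/Z[0]\big)\ge c\rho .
\]
The monomer density $tm(t)$ is increasing, so the integral is at most $\varepsilon\rho+\rho m(\rho)\log(1/\varepsilon)$ for any $\varepsilon\in(0,1)$. Take $\varepsilon=c/2$.
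\end{proof}

\subsection{Gaussian domination}

For a cube $Q$ let $\phi_i(M,Q)$ be the sum of $\pm(\one_{e\in M}-\frac1{2d})$ over the edges $e$ of $Q$ parallel to $\boldsymbol e_i$. The sign is $+$ when $\boldsymbol e_i$ points from black to white.

We also colour the components independently. A loop is $+$ or $-$ with equal probability, and an open path is $+$ with probability $\frac34$. Let $\sigma_e=\pm1$ be the colour of the component containing $e$, and $\sigma_e=0$ if there is none. Let $\bar\sigma=\lim_L\E\sigma_e$, so that $\bar\sigma\ge c$ by Lemma \ref{lem:open}. A \emph{class} of edges is an orbit under translations by $2\Z^d$.

\begin{proposition}\label{prop:GD}
The following bounds hold uniformly in $\rho\le1$.
\begin{enumerate}
\item[(a)] $Z(A)\le C^{|A|}Z$. If $Q$ has an even number $r$ of vertices per side, the matchings of $\T_L\setminus A$ with $|\phi_i(M,Q)|\ge\delta r^d$ have total weight at most $C^{|A|+1}e^{-c\delta^2r^d}Z$.
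\item[(b)] If $v$ is finitely supported on one class, then
\[
\limsup_{L\to\infty}W_A\Big[e^{\sum_ev_e(\sigma_e-\bar\sigma)}\Big]\le C^{|A|}\exp\Big(C\sum_{e,e'}\frac{|v_e||v_{e'}|}{(1+\operatorname{dist}(e,e'))^{d-2}}\Big).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: an operator inequality.} Let $(O_i)$ be commuting operators of norm at most $C$ on a finite tensor product. Suppose that each shares tensor factors with at most $\Delta$ others. Put $\mathcal L_i(Y)=O_i^*YO_i$ and, for a set $U$ of indices, $N_U=\prod_{i\in U}e^{-\beta\mathcal L_i}(1)$. We claim that, for $\beta>0$ small depending only on $C$ and $\Delta$,
\[
0\le\tfrac12N_U\le N_{U\cup\{i\}}\le2N_U\qquad(i\notin U).
\]
We use induction on $|U|$, as in the Lov\'asz local lemma. Let $U'$ be obtained from $U$ by deleting the indices which share a factor with $i$. Then $N_{U'}$ commutes with $O_i$ and $O_i^*$, so
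\[
0\le\mathcal L_i^k(N_U)\le2^\Delta\mathcal L_i^k(N_{U'})\le2^\Delta C^{2k}N_{U'}\le4^\Delta C^{2k}N_U .
\]
Summing the exponential series proves the claim.

Let $N\ge0$ correspond to the full index set, and let $T$ be self-adjoint. Let $\xi_i$ be independent rotation invariant complex Gaussian variables with $E|\xi_i|^2=\beta$. Write $\xi O=\sum\xi_iO_i$ and $P_\xi=Te^{(\xi O)^*}Ne^{\xi O}T\ge0$. Gaussian integration gives $EP_\xi=T^2$ and, for real $a$,
\[
Te^{(aO)^*}e^{-aO}T=e^{|a|^2/\beta}\,E\big[e^{a\cdot(\xi-\bar\xi)/\beta}P_\xi\big].
\]
The factor in front of $P_\xi$ has modulus one, so the last expectation equals $|T|V|T|$ with $\|V\|\le1$. Thus, in every Schatten norm,
\begin{equation}\label{eq:schatten}
\|Te^{(aO)^*}e^{-aO}T\|_q\le e^{|a|^2/\beta}\|T^2\|_q .
\end{equation}

\emph{Step 2: transfer matrices.} Both models can be written as follows. There is a commutative algebra with a basis $(u_\tau)$ indexed by the possible states $\tau$ of an edge, a linear form $\operatorname{tr}$ and an invertible element $z$. A vertex $x$ has weight $\operatorname{tr}(z\prod_{e\ni x}u_{\tau(e)})$.
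\begin{itemize}
\item For one matching the basis is $1,u$ with $u^2=0$. The form $\operatorname{tr}$ is the coefficient of $u$, and $z=1+\rho u$.
\item For the coloured model the basis is $1,u_+,u_-,u_2$. Here $u_\pm^2=u_2$, and all other products of $u_+,u_-,u_2$ vanish. The form $\operatorname{tr}$ is the coefficient of $u_2$, and $z=1+\rho(\sqrt{3/2}\,u_++\sqrt{1/2}\,u_-)+\rho^2u_2$.
\end{itemize}
At a vertex of $A$, the element $z$ is replaced by its coefficient of $\rho$.

The transfer matrix in a direction $j$ is the real symmetric matrix $T=XB$. Here $X$ is the tensor product over a layer of the invertible matrices $(\operatorname{tr}u_\tau u_{\tau'})$. The operator $B$ multiplies by $z$ at each vertex and by $\sum_\tau u_\tau\otimes u_\tau$ at each edge of the layer. It is a product of commuting invertible local operators. Hence conjugation by $T^{\pm1}$ enlarges the support and the norm of a local operator by bounded amounts.

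Let $s_e$ be a bounded function of the state of $e$. We claim that in either model, with the weights normalised as in the statement,
\begin{equation}\label{eq:GD}
\text{the integral of }\exp\Big(\sum_ea_e(s_{e+k\boldsymbol e_j}-s_e)\Big)\text{ is at most }C^{|A|}e^{C|a|^2}.
\end{equation}
Here $k=2$ if the edges in the sum are parallel to $\boldsymbol e_j$, and $k=1$ if they are orthogonal to it. Terms with $|a_e|$ above a small constant are at most $Ca_e^2$, so we may drop them. By H\"older's inequality we may assume that the edges $e$ lie in every second layer.

For parallel edges, $s_e$ is a diagonal operator and we take $O_e=Ts_eT^{-1}$. The left side of \eqref{eq:schatten} then involves $e^{as}T^2e^{-as}$. For orthogonal edges we let $O_e^*$ be multiplication by $(\sum s(\tau)u_\tau\otimes u_\tau)(\sum u_\tau\otimes u_\tau)^{-1}$. The matrix $Te^{(aO)^*}=e^{aO}T$ is then the transfer matrix of a layer with extra edge weights $1+a_es_e+O(a_e^2)$.

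In both cases we group the layers in pairs, apply H\"older's inequality for the trace and use \eqref{eq:schatten} with $q=L/2$. A vertex of $A$ inserts a bounded local operator, which we conjugate to the outside of its pair at a cost $C$. This proves \eqref{eq:GD}.

\emph{Step 3.} For (a), choose $j\ne i$ and pair each edge of $Q$ with its translate by $\boldsymbol e_j$. The signs of the two are opposite, so \eqref{eq:GD} and Markov's inequality apply.

For (b), subtract from $v$ its mean over the class. The result is the divergence of a flow with steps $2\boldsymbol e_j$. Since $d>2$, the least energy of such a flow is at most $C$ times the double sum in (b) in the limit $L\to\infty$. Apply \eqref{eq:GD} and H\"older's inequality. Finally, at fixed $\rho$ the components have exponential tails and correlations decay \cite{vdB,Q}. So the average of $\sigma$ over the class tends to $\bar\sigma$ in $\P$-probability, and therefore in $W_A$-measure.
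\end{proof}

\subsection{Regular configurations}

We use the scales
\[
r=(\log n)^{0.36},\qquad h=(\log n)^{0.95},\qquad \ell=\exp\big((\log n)^{0.9}\big),\qquad\ell_1=60\ell(\log n)^2 ,
\]
with $r$ even. A matching is \emph{$\delta$-flat} in a region if $|\phi_i(M,Q)|\le\delta r^d$ for all $i$ and all cubes $Q$ of side $r$ in the region. The constant $\delta_0$ below comes from Lemma \ref{lem:repair}.

The \emph{shells} of a site $x$ are the sets of sites whose distance from $x$ is within $2\ell$ of $10i\ell$, for $1\le i\le5(\log n)^2$. Given a set $\mathcal H$ of open paths, we call $x$ \emph{$\mathcal H$-deserted} if at least $(\log n)^2$ of its shells contain a cube of side $h/2$ in which no edge belongs to an open path outside $\mathcal H$.

Let $A\subset\Lambda_{10n}$ with $|A|\le4$. We call $\omega$ \emph{regular} if the following hold.
\begin{enumerate}
\item[(R1)] All vertices of $\Lambda_{10n}\setminus A$ have degree two.
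\item[(R2)] If at most $(\log n)^{0.05}$ single edges of $\Lambda_{10n}$ are removed, both matchings of every splitting are $\delta_0/2$-flat in $\Lambda_{10n}$.
\item[(R3)] For any $\log n$ components, every cube of side $(\log n)^{10d}$ in $\Lambda_{10n}$ contains a cube of side $4h$ which avoids them.
\item[(R4)] For $2\le k\le n^d$ and any set $\mathcal H$ of at most $k$ open paths, at most $k^{d+1}\ell_1^{2d}$ sites of $\Lambda_{5n}$ are $\mathcal H$-deserted.
\end{enumerate}

\begin{lemma}\label{lem:regular}
The total mass of $W_A$ is at most $C$, and $W_A(\omega\text{ is not regular})\le\exp(-(\log n)^{1.07})$.
\end{lemma}
\begin{proof}
Proposition \ref{prop:GD}(a) gives the first bound, and shows that (R1) fails with weight at most $C\rho n^d$.

For (R2), fix the removed edges and a cube $Q$. Loops inside $Q$ contribute the same to $\phi_i$ in both of their splittings. So if one splitting violates the bound in $Q$, a fraction $2^{-Cr^{d-1}}$ of all splittings do. By Proposition \ref{prop:GD}(a) and a union bound, the weight is at most $n^{C(\log n)^{0.05}}2^{Cr^{d-1}}e^{-cr^d}$. This suffices, since $r^d\ge(\log n)^{1.08}$.

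If (R3) fails in a cube of side $t=(\log n)^{10d}$, the components contain $ch^{-d}t^d$ of its edges in one class. Colour them all $+$ or all $-$. With conditional probability at least $\frac124^{-\log n}$, the sum of $\sigma-\bar\sigma$ over that class in the cube then has modulus at least $ch^{-d}t^d$. By Proposition \ref{prop:GD}(b) this has weight at most $C\exp(-ch^{-2d}t^{d-2})$.

If (R4) fails, there are $k$ deserted sites at mutual distances at least $3k\ell_1$. They give $k'=k(\log n)^2$ cubes. With conditional probability at least $\frac124^{-k}$, all paths of $\mathcal H$ are coloured $-$ and the sum of $\sigma$ over one class in these cubes is non-positive. Let $-v$ be constant on these edges, with mass about $t$ per cube. The cubes are so far apart that the double sum in Proposition \ref{prop:GD}(b) is at most $Ct^2k'h^{2-d}$. As $\bar\sigma\ge c$, optimising over $t$ bounds the weight by $C\exp(-ck'h^{d-2})$. The number of choices of the cubes is at most $n^{Ck}\ell_1^{Ck'}=\exp(o(k'h))$.
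\end{proof}

\subsection{Local surgery}

An \emph{obstacle} is the image under an automorphism of one of the sets
\[
\emptyset,\qquad\{0,1\}\times\{0\}\times[-2j,-1],\qquad K_0\cup\big(\{0,1\}\times\{0\}\times(-\infty,-1]\big).
\]

\begin{lemma}\label{lem:repair}
There are $\delta_0,C_0>0$ such that the following holds for all large even $r$ and all $t\ge r/\delta_0$. Let $K$ be an obstacle and let $M$ be a matching of $\Z^d\setminus K$. Suppose that in $\Lambda_{C_0t}$ it is $\delta_0$-flat and covers everything except a set $U\subset\Lambda_t$ with $|U|\le100$. Suppose that $U$ has equally many black and white vertices, possibly after setting aside one vertex $u_*$. Then, by changing at most $C_0t$ edges in $\Lambda_{C_0t}$, one can cover $U\setminus\{u_*\}$ in addition to the vertices already covered, leaving $u_*$ uncovered.
\end{lemma}

\begin{proof}
The graph $H=\Z^d\setminus K$ is uniformly roughly isometric to $\Z^d$. Hence its finite sets satisfy $|\partial V|\ge c|V|^{1-1/d}$. It also carries edge weights $x_e\ge\frac1{2d}$ which sum to one at each vertex and equal $\frac1{2d}$ away from $K$. Indeed, for each direction, the vertices whose neighbour in that direction is in $K$ can be paired along edges, and we add $\frac1{2d}$ on these edges.

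Orient each edge outside $M$ from black to white, with flow $g_e=x_e$. Orient each edge of $M$ from white to black, with flow $g_e=1-x_e$. All flows lie in $[\frac1{2d},1]$. The divergence is $1$ at uncovered black vertices, $-1$ at uncovered white vertices, and $0$ elsewhere. By symmetry let $u_*$ be black. It suffices to find a directed path of length at most $Ct$ from a black to a white vertex of $U\setminus\{u_*\}$, since we can augment $M$ along it and repeat.

Suppose that there is no such path of length at most $(k+1)t$, for a large constant $k$. Fix a black $b$ and a white $w$ in $U\setminus\{u_*\}$. For $j\le t$, the set reached from $b$ in $j$ steps has non-negative total divergence. So a fixed fraction of its boundary edges is outgoing. By isoperimetry, at least $ct^d$ vertices are reached from $b$ in $t$ steps. Likewise, the set from which $w$ is reached in $j$ steps has non-positive total divergence, and at least $ct^d$ vertices reach $w$ in $t$ steps.

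Let $u$ be the directed distance from $b$, truncated at $kt$, and extended to $K$ by the value at a nearest vertex. Then $u\le t$ on the first of these sets and $u=kt$ on the second. Let $V(s)$ be the total variation of $u$ in $\Lambda_s$. The Poincar\'e inequality gives $V(3t)\ge c(k-1)t^d$.

Along an oriented edge $u$ increases by at most one. Hence, for a smooth cutoff $\chi\ge0$ on scale $t$, summation by parts gives
\begin{equation}\label{eq:parts}
\sum_e\chi g_e|\nabla_eu|\le Ct^d-\sum_e\chi g_e\nabla_eu\le Ct^d+\Big|\sum_eg_e\,u\,\nabla_e\chi\Big|+Ckt .
\end{equation}
This first gives $V(8t)\le Ckt^d$. Now take $\chi$ equal to one on $\Lambda_{4t}$ and supported in $\Lambda_{6t}$. Cut space into cubes of side $r$, and replace $u$ and $\nabla\chi$ by constants on each. By the Poincar\'e inequality this changes the last sum by at most $C(r/t)(V(8t)+kt^d)$. By flatness, what remains is at most $C(\delta_0+1/r)kt^d$. Thus $V(3t)\le Ct^d+C(\delta_0+1/r)kt^d$. This is a contradiction if $\delta_0$ is small and $k$ is large.
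\end{proof}

In particular we can \emph{move} an uncovered vertex to any site of its colour within distance $t$. To do so, delete the dimer at that site and let the site be $u_*$. Moving a source in this way gives a source.

Let $C_1$ be a large constant. A \emph{hairpin} of a collection $\Gamma$ is a placement in whose coordinates $\Gamma$ meets the \emph{cube} $[-C_1r,h]^d$ exactly in one arc. This arc consists of the \emph{tip} $p_1p_2$ and of the straight segments from $p_1$ and $p_2$ in direction $-\boldsymbol e_3$. The \emph{core} of the hairpin is $[h/4,3h/4]^d$.

\begin{lemma}\label{lem:surgery}
Let $\omega$ satisfy (R1) and (R2). The following degree-preserving changes are possible in $\Lambda_{9n}$.
\begin{enumerate}
\item[(a)] Suppose that a cube of side $4h$ meets no component and is adjacent to a vertex $u$ of a component $\eta$, with $\operatorname{dist}(u,A)>10h$. If $\eta$ is a loop, let $e'$ be an edge of $\eta$ in $\Lambda_{10n}$ at distance more than $10h$ from $u$. By changing at most $Cr^2$ edges within distance $h$ of $u$, we can create a hairpin of the collection of all components, with tip within distance $h$ of $u$. It lies on an open path or on a component containing $e'$.
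\item[(b)] Let $J$ be fixed. Let $\Gamma$ be a set of components containing $A$, with $J$ hairpins whose cubes are disjoint. Suppose that distinct open paths $\eta_1,\dots,\eta_J\notin\Gamma$ have edges in the respective cores. By changing at most $CJh$ edges in these cubes, leaving $\Gamma$ untouched, we can put the $J$ placements in state 1. The $2J$ arms which leave their ports $p_3,p_4$ are then disjoint and run to ends of open paths.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Choose a straight $2\times1$ tube in the empty cube, with base within distance $Cr$ of $u$. It points into the cube, stays at distance at least $2C_0r/\delta_0+C_1r$ from the boundary, and has even length $C_2r$. In the empty cube $\omega$ is a doubled matching. We free the tube from this matching one $2\times2$ square at a time, each time deleting the dimers which meet the square and applying Lemma \ref{lem:repair}. This changes $Cr^2$ edges and creates no component.

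Next remove an edge of $\eta$ at $u$, and also $e'$ if $\eta$ is a loop. Split so that the two ends at $u$ are sources. With the tube as obstacle, move them to the two sites below its base. The paths from these sources do not join each other, so each ends at an end of an open path or of $e'$. Join the two sources by the U-shaped path which fills the tube, and restore $e'$. The moves take place within distance $Cr$ of the base, with $C$ independent of $C_2$. For large $C_2$, and with the coordinate axes pointing into the empty cube, the far end of the tube is therefore a hairpin.

(b) Remove an edge of each $\eta_j$ in its core, and split so that all $2J$ new ends are sources. In each cube move the two sources, in steps of length of order $r$, to within distance $Cr$ of the tip. Delete the dimers which meet $K_0\setminus\Gamma$. Apply Lemma \ref{lem:repair} to each matching, with the third kind of obstacle, so as to leave the sources at $p_3-\boldsymbol e_3$ and $p_4-\boldsymbol e_3$. If $C_1$ is large, all of this happens inside the cube. Finally put $K_0$ in state 1 and join $p_3,p_4$ to the sources. The last assertion holds because no path joins two sources.

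In both parts, each cube of side $r$ sees $O(r^2)=o(r^d)$ changes, so $\delta_0$-flatness is maintained.
\end{proof}

The next lemma lets us perform a surgery as if no other components were present.

\begin{lemma}\label{lem:double}
Let $\Gamma$ be as in \eqref{eq:square}. Let $\mathcal M$ be the set of matchings $M$ of $\T_L\setminus\Gamma$ such that $\Gamma+M+M'$ is regular for some $M'$. For $M\in\mathcal M$, the configuration $\Gamma+2M$ satisfies (R1) and (R2).

Suppose that $\mathcal M\ne\emptyset$ and that for each $M\in\mathcal M$ we are given a degree-preserving change of $\Gamma+2M$. Suppose that it affects at most $s$ edges of a fixed set of $(\log n)^C$ edges. Then one of these changes produces a configuration whose collection $\Gamma'$ of components satisfies
\[
W_A(\Gamma,\ \omega\text{ regular})\le(\log n)^{Cs}\,W_A(\Gamma').
\]
\end{lemma}
\begin{proof}
After removing single edges, each matching in a splitting of $\Gamma+2M$ also occurs in a splitting of $\Gamma+M+M'$. This gives the first assertion.

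The left side is at most \eqref{eq:square} with $Z(\Gamma)$ replaced by the weight of $\mathcal M$. There are at most $(\log n)^{Cs}$ possible changes, so one of them is used on a fraction $(\log n)^{-Cs}$ of this weight. That change determines $\Gamma'$, which is the set of edges of odd multiplicity. It maps $\Gamma+2M$ injectively to $\Gamma'+2\tilde M$, where $\tilde M$ has the same monomers as $M$. So the weight of $\mathcal M$ is at most $(\log n)^{Cs}Z(\Gamma')$. Finally, $\#\Gamma$ and $\#\Gamma'$ differ by at most $2s$.
\end{proof}

\subsection{Existence of hairpins}

\begin{proposition}\label{prop:hairpin}
Outside a set of systems of negligible weight, every vertex $x\in\Gamma\cap\Lambda_{6n}$ at distance more than $\ell$ from the ends of $\Gamma$ has the tip of a hairpin within distance $\ell$.
\end{proposition}

\begin{proof}
Fix $x$ and the set $A$ of ends. Only hairpins with tip in $x+\Lambda_\ell$ will be counted. Let $\mathcal S_0$ be the set of systems through $x$ with ends $A$ and no hairpin. Put $J=(\log n)^{0.15}$ and $D_j=\ell(100J)^{-j-1}$. We will insert $J$ hairpins in turn. This gains a large factor from the choice of their positions, and we will show that the positions can be recovered at a smaller cost. The surgery may split off loops, which we keep as part of the collection.

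\emph{The construction.} Suppose that $\Gamma_{j-1}$ has been obtained from $\Gamma_0\in\mathcal S_0$ by surgeries at $u_1,\dots,u_{j-1}$. Suppose also that the component carrying the last hairpin reaches distance $D_{j-1}$ from it. For $j=1$ we use instead the path through $x$. Each loop of $\Gamma_{j-1}$ passes within distance $h$ of some $u_i$, and $\#\Gamma_{j-1}\le CJr^2<\log n$.

Assume that $\Gamma_{j-1}$ occurs in a regular configuration. On the component just mentioned, within distance $D_{j-1}$ of the last hairpin, choose $\sqrt\ell$ points. We take them at mutual distances at least $(\log n)^{11d}$, and at distance at least $3D_j$ from all $u_i$. Near each point, (R3) gives a cube of side $4h$ avoiding $\Gamma_{j-1}$. Slide it towards the point until it is adjacent to a vertex $u_j$ of $\Gamma_{j-1}$.

Apply Lemmas \ref{lem:surgery}(a) and \ref{lem:double} at $u_j$. If $u_j$ is on a loop, take $e'$ near an earlier $u_i$. We obtain $\Gamma_j$, with a new hairpin whose component reaches distance $D_j$. Let $\mathcal S_j$ be the set of all collections obtained in this way. Each of them has at most $(\log n)^C$ hairpins, all near the $u_i$.

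\emph{The gain.} Let $w_j=\sum_{\Gamma\in\mathcal S_j}W_A(\Gamma)$. Let $N$ be the largest number of members of one $\mathcal S_j$, $j\le J$, which occur in a single configuration. The site $u_j$ is close to a hairpin of $\Gamma_j$. So a given $\Gamma_j$ arises from at most $(\log n)^{Cr^2}=\ell^{o(1)}$ pairs $(\Gamma_{j-1},u_j)$. Therefore
\begin{equation}\label{eq:gain}
w_j\ge\ell^{1/3}\big(w_{j-1}-Ne^{-(\log n)^{1.07}}\big),\qquad w_J\le CN .
\end{equation}
We show below that $N\le\exp((\log n)^{1.04})$. Since $\ell^{J/3}=\exp(\frac13(\log n)^{1.05})$, \eqref{eq:gain} then forces $w_0\le\exp(-(\log n)^{1.01})$. A sum over $x$ and $A$ concludes the proof.

\emph{Recovering the positions.} Let $\mathcal P$ be any family of disjoint paths and loops, let $\eta\in\mathcal P$, and fix $j$. Call a hairpin $g$ of $\{\eta\}$ a \emph{candidate} if it is a hairpin of some $\Gamma\in\mathcal S_j$ with $\eta\in\Gamma\subset\mathcal P$. For each candidate choose such a $\Gamma$ and put $\mathcal A_g=\Gamma\setminus\{\eta\}$. Let $\mathcal B_g$ be the set of members of $\mathcal P\setminus\{\eta\}$ which meet the cube of $g$.

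We have $\mathcal A_g\cap\mathcal B_g=\emptyset$. If $\mathcal A_g\cap\mathcal B_{g'}=\emptyset$, then $g'$ is also a hairpin of $\Gamma$. For each $g$ this happens for at most $(\log n)^C$ candidates $g'$. Hence we can keep a fraction $(\log n)^{-C}$ of the candidates so that $\mathcal A_g\cap\mathcal B_{g'}\neq\emptyset$ whenever $g\ne g'$.

Bollob\'as' theorem \cite{Bol} states that such a family of pairs has at most $\binom{a+b}a$ members if all $|\mathcal A_g|\le a$ and all $|\mathcal B_g|\le b$. Here $a=CJr^2$ and $b=Ch^d$. So there are at most $\exp((\log n)^{0.88})$ candidates.

Now let $\mathcal P$ be the family of components of a configuration, and let $\Gamma_j\subset\mathcal P$. Specify the last hairpin, in at most $C\ell^d$ ways. Next specify the last change, and which members of $\mathcal P$ through the changed vertices belong to $\Gamma_j$. There are $(\log n)^{Cr^2}$ choices. These data determine the members of $\Gamma_{j-1}$ through the changed vertices. Substitute them for all members of $\mathcal P$ through those vertices. We get a new disjoint family which contains $\Gamma_{j-1}$.

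The component carrying the previous hairpin passes within distance $(\log n)^{11d}$ of $u_j$, so there are $(\log n)^C$ choices for it. The previous hairpin is one of its candidates. We continue in this way down to $\Gamma_0$, which is determined by $A$. Thus $N\le C\ell^d\exp(2J(\log n)^{0.88})$, as required.
\end{proof}

\subsection{Cutting at hairpins}

Let $\eta$ be an arc of a system $\Gamma$. A site is \emph{rich for $\eta$} if at least $(\log n)^2$ of its shells contain the cube of a hairpin of $\Gamma$ whose tip is on $\eta$. Put $\beta=1/(4d)$ and $\alpha=\beta/(4d)$.

\begin{proposition}\label{prop:cut}
Fix $\varepsilon>0$. Outside a set of systems of negligible weight, the following holds. Let $I\subset\Lambda_{3n}$ and $\eta$ be disjoint arcs of $\Gamma$, with $|I|\ge n^\varepsilon$. Let $S$ be the neighbourhood of $I$ of some radius in $[0,n]$. Then at most $|S|^{1-\beta}$ sites of $S$ are rich for $\eta$.
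\end{proposition}

\begin{proof}
Let $\Gamma$ violate the assertion. We may take $\eta$ to start in $\Lambda_{5n}$. Let $S^+$ be the $\ell_1$-neighbourhood of $S$, so that $|S^+|=|S|^{1+o(1)}$. Put $k=|S|^{2\beta}$ and $\Delta=|S^+|/k$.

Consider a regular configuration containing $\Gamma$. Let $\mathcal H$ consist of the paths of $\Gamma$ and of the open paths with more than $\Delta$ vertices in $S^+$. Then $|\mathcal H|\le k+2$. Since $2\beta(d+1)<1-\beta$, (R4) shows that most of the rich sites are not $\mathcal H$-deserted. Hence $\eta$ has $|S|^{1-\beta-o(1)}$ hairpins with disjoint cubes in $S^+$, each with an open path outside $\mathcal H$ in its core.

Each of these open paths meets at most $\Delta$ of the cubes. So, for fixed $J$, there are $|S|^{J(1-\beta)-o(1)}$ ways to choose $J$ of the hairpins together with distinct paths $\eta_1,\dots,\eta_J\notin\mathcal H$.

Apply Lemma \ref{lem:double} to $\Gamma\cup\{\eta_1,\dots,\eta_J\}$. The change is that of Lemma \ref{lem:surgery}(b), followed by putting the $J$ placements in state 2. At a cost $(\log n)^{CJh}=n^{o(1)}$, this cuts $\eta$ at the $J$ tips and extends each piece by arms which run to monomers. These arms consist of vertices of the $\eta_j$ and of changed vertices. Each of them therefore has at most $2J\Delta$ vertices in $S^+$.

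We now count the choices whose result occurs in a given configuration. The arc $I$ is intact. So $I$, $S$ and the first edge of $\eta$ can be specified in $n^C$ ways, with $C$ independent of $J$. Follow the path from the start of $\eta$ to its end. The first cut is at one of its last $2J\Delta+C$ visits to $S^+$. Once that placement is specified, the next piece of $\eta$ starts at one of its ports, and we repeat. There are thus $(CJ\Delta)^J$ choices for the cuts. Given these, there are $n^{o(1)}$ choices for the change and for the components involved.

The sum over $A$ of the masses of $W_A$ is at most $n^C$. Up to irregular configurations, the weight of the violating systems is therefore at most
\[
n^{C+o(1)}\max_{|S|\ge n^\varepsilon}\big(\Delta/|S|^{1-\beta}\big)^J\le n^{C-J\varepsilon\beta+o(1)} .
\]
Since $J$ is arbitrary, this is negligible.
\end{proof}

\begin{lemma}\label{lem:own}
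Fix $\varepsilon>0$. Outside a set of systems of negligible weight, at least half of the vertices of every arc $I\subset\Lambda_{3n}$ with $|I|\ge n^\varepsilon$ are rich for $I$.
\end{lemma}
\begin{proof}
The arc $I$ crosses all shells of each of its vertices. By Proposition \ref{prop:hairpin}, all but a bounded number of these shells contain the cube of a hairpin. So each vertex of $I$ is rich for $I$ or for one of the at most three arcs of $\Gamma\setminus I$. Apply Proposition \ref{prop:cut} with $S=I$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}

\emph{Part (ii) on the torus.} By Lemma \ref{lem:arcs}, applied with ends in $\Lambda_{9n}$, it suffices to consider disjoint arcs $I,\eta$ of a system. Suppose that $\eta$ has $m>n^\alpha$ vertices within distance $n^\alpha+1$ of $I$. By Lemma \ref{lem:own}, each is within distance $n^\alpha$ of a site which is rich for $\eta$. Proposition \ref{prop:cut}, for the neighbourhood of radius $3n^\alpha$, gives
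\[
m\le Cn^{d\alpha}(n^{1+d\alpha})^{1-\beta}=o(n^{1-\alpha}).
\]

\emph{Part (iii) on the torus}, with `open' in place of `infinite'. Let $\gamma$ be the component of $I$. Apply Lemmas \ref{lem:arcs} and \ref{lem:own} to an arc which contains $I$ and all of $\gamma\cap\Lambda_{9n}$. Then use (R4) with $\mathcal H\subset\{\gamma\}$, and the independence of the marks. Outside a negligible event, we find on $I$ at least $n^{1-o(1)}$ active hairpins of $\gamma$ with disjoint cubes and with other open paths in their cores. By (ii), each path meets at most $n^{1-\alpha}$ of the cubes. So there are $n^{J-o(1)}$ ways to apply Lemma \ref{lem:surgery}(b) to $\omega$ itself. Each gives a configuration $\omega'$ with $\P(\omega')\ge n^{-o(1)}\P(\omega)$.

Suppose that $\omega$ has no junction of the required kind on $I$. Then, outside the $J$ cubes, every such junction of $\omega'$ involves one of the $O(Jh)$ components through a changed vertex. If $\omega'$ satisfies (ii), it has at most $n^{1-\alpha+o(1)}$ such junctions, and hence at most $n^{J(1-\alpha)+o(1)}$ preimages. The other $\omega'$ have negligible probability and at most $n^{CJ}$ preimages each. The probability of failure is thus at most $n^{-J\alpha+o(1)}$ plus a negligible term, for every $J$.

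\emph{Long returns.} Fix $t$. Call a vertex $T$-returning if its component contains another vertex within distance $t$ whose distance along the component is at least $T$. By (ii), an arc of $T$ vertices contains at most $Ct^dT^{1-\alpha}$ such vertices, outside an event of probability negligible in $T$. Averaging along components and using translation invariance gives
\begin{equation}\label{eq:return}
\limsup_{\rho\to0}\limsup_{L\to\infty}\P(o\text{ is $T$-returning})\le C_tT^{-\alpha}.
\end{equation}

\emph{Passage to the limit.} A failure of (ii) is witnessed by finitely many edges, so (ii) passes to the limit. Monomers disappear from any fixed box as $\rho\to0$. Hence open paths become infinite paths, which gives (iii). By Lemma \ref{lem:open}, it also gives the existence of infinite paths.

Take $A=\emptyset$ in Proposition \ref{prop:GD}(b) and expand to second order. The sum of $\sigma$ over a class in $\Lambda_{R+1}$ has variance at most $CR^{d+2}$. Given $\omega$, its variance is at least $\frac34$ times the sum over components of the squared number of their edges in that set. This proves the bound in (i), uniformly in $\rho$.

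The covariance of two bounded local observables of $M^1$ is at most a constant times the probability that a component meets both supports. To see this, exchange $M^1$ and $M^2$ on the components which meet the first support. By the bound just proved, absolute covariances tend to zero in Ces\`aro mean. So $\mu$ is weakly mixing and $\P$ is ergodic.

The second assertion of (iv) follows from \eqref{eq:weight}. The third holds on the torus. It passes to the limit because, by \eqref{eq:return}, the partition of a finite set into components is uniformly approximable by local events.

For the first assertion, \eqref{eq:weight} shows that a flip preserves the weight when the strands lie on two different open paths. If they do not, two of the four arms of the junction are joined to each other. If moreover the arms are disjoint for $T$ steps, then in one of the three states a port is $T$-returning. By \eqref{eq:return}, this has vanishing probability as $T\to\infty$. \qed

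\section{Comparison with a reversible walk}\label{sec:walk}

From now on $\P$ is the infinite volume measure of Theorem \ref{thm:key}. A \emph{step} is a directed edge of an infinite path which is not contained in the box of a junction. Let $\lambda>0$ be the expected number of steps starting at the origin. Flips of proper junctions do not change the set of steps.

Starting from a step $\zeta_0$, the path gives a sequence of steps $\zeta_t$ with midpoints $X_t$. We write $S$ for the time shift. For a vector field $f$, let $Y_m$ be the integral of $f(x/R)\cdot dx$ along the path from $X_0$ to $X_m$. The route inside a junction is determined by the ports which are used. So $Y_m$ is a function of $\zeta_0,\dots,\zeta_m$ and the marks. It is \emph{odd}, in the sense that it changes sign when the trajectory is reversed.

We work in two settings at once. In the \emph{stationary} setting $f$ is constant and all functionals are translation invariant. In the \emph{localised} setting $f\in C_c^\infty$. We put, respectively,
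\[
\langle F\rangle=\frac1\lambda\sum_{e\text{ starting at }o}\E[\one_{e\text{ is a step}}F],\qquad
\langle F\rangle=\frac1{\lambda R^d}\sum_e\E[\one_{e\text{ is a step}}F],
\]
with $\zeta_0=e$. Both measures are invariant under shift and reversal; in the first case this is the mass transport principle. We write $\|\cdot\|_q$ for the corresponding norms.

A functional is \emph{tame} if it is bounded by a fixed power of $n$ and, in the localised setting, vanishes unless $|X_0|\le C(R+n)$. For tame functionals, the exceptional events of Theorem \ref{thm:key} near $X_0$ contribute negligible errors, uniformly in $R$.

\subsection{The walk}

Put $\theta=\alpha/10$ and, given $n$, $p=n^{\theta-1}$. The \emph{walk} moves in the fixed environment $\omega$ by following its path. At a proper junction it takes each of the two ports of the other strand with probability $p$, which we call a \emph{jump}. Given $\omega$, it is a Markov chain which preserves the counting measure on steps, and its reversal is the same chain. We write $\langle\cdot\rangle^*$ and $\|\cdot\|_q^*$ for its averages and norms.

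A trajectory is \emph{clean} if the pieces between its jumps lie on pairwise different paths. This property is inherited by sub-trajectories and by the reversal.

\begin{lemma}\label{lem:compare}
For every tame $F\ge0$ which depends on at most $3n$ steps,
\[
\langle F\rangle=(1+O(n^{-\theta}))\,\langle F\,\one_{\rm clean}\rangle^*+\text{negligible}.
\]
Moreover, let $|F|\le1$ and $|\Phi(\omega,e)|\le1$. Suppose that $\Phi$ changes by at most $\varepsilon$ whenever we flip at most $n^{2\theta}$ proper junctions ahead of $e$ whose other strands are on different paths. Then, for each $e$, the values of $\E[\one_{e\text{ is a step}}\Phi F]$ for the path and for the walk differ by at most $\varepsilon+O(n^{-\theta})$.
\end{lemma}

\begin{proof}
Let $\zeta$ be the first $3n$ steps of the path in $\omega$, and let $s$ be the number of proper junctions on it. Flip each of these independently, to each of its two other states with probability $p$. A given outcome $\omega'$ with $k$ flips has probability $p^k(1-2p)^{s-k}$. We have $k\le n^{2\theta}$ up to a negligible error. By Theorem \ref{thm:key}(ii), the other strands of the flipped junctions lie on different paths, except with conditional probability $Cp^2n^{2-\alpha}=O(n^{-\theta})$.

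In that case $\zeta$ is a clean trajectory of the walk in $\omega'$, with jumps at the flipped junctions. Every clean trajectory arises exactly once in this way. The flips can be done one at a time, each at a proper junction. So $\omega\mapsto\omega'$ preserves the measure, by Theorem \ref{thm:key}(iv).

The walk gives $\zeta$ probability $p^k(1-2p)^{s'-k}$, where $s'$ counts its visits to proper junctions of $\omega'$. Suppose that a visit is proper in only one of $\omega,\omega'$. Then its other strand is on one of the $k+1$ paths involved, and outside the current piece of $\zeta$. Theorem \ref{thm:key}(ii), applied in either configuration, gives $|s-s'|\le C(k+1)^2n^{1-\alpha}$. Hence $(1-2p)^{s-s'}=1+O(n^{-\theta})$. This proves the first claim. Taking $F=1$ shows that the walk is clean with probability $1-O(n^{-\theta})$, and the same correspondence then gives the second claim.
\end{proof}

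Let $n^{1-\theta/2}\le m\le N\le n$, with $N$ a multiple of $m$. Let $a$ be an odd tame functional of $\zeta_0,\dots,\zeta_m$. For the walk, let $\tilde a$ be $a$ times the indicator that these steps are clean. For $0\le u<m$, consider the variables $\tilde a\circ S^{u+im}$ with $0\le i<N/m$.

Let $M_u$ be their sum after centring each one conditionally on $\omega$ and on the first step of its block. Let $M'_u$ be their sum after centring conditionally on $\omega$ and on the last step. These are a forward and a backward martingale, and both have $L^2$ norm at most $\sqrt{N/m}\,\|\tilde a\|_2^*$.

\begin{lemma}\label{lem:LZ}
For every $q\ge2$,
\[
\Big\|\frac1m\sum_{t<N}\tilde a\circ S^t-\frac1m\sum_{u<m}\frac{M_u+M'_u}2\Big\|_q^*\le C_q\big(1+n^{-\theta/5}\sqrt{N/m}\big)\|a\|_q+\text{negligible}.
\]
\end{lemma}

\begin{proof}
Let $g(e)$ be the conditional mean of $\tilde a$ given $\omega$ and $\zeta_0=e$. Since $\tilde a$ is odd, its conditional mean given $\omega$ and $\zeta_m=e$ is $-g(\bar e)$, where $\bar e$ is the reversed step. Up to boundary terms of norm $C\|g\|_q^*$, the difference to be estimated is therefore
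\[
\frac1{2m}\sum_{t<N}\big(g(\zeta_t)-g(\bar\zeta_t)\big).
\]
By Lemma \ref{lem:compare}, $\|g\|_q^*\le C\|a\|_q$ up to a negligible error.

At a proper junction, let $b_i$ be the sum of $g(e)-g(\bar e)$ along the path which leaves port $i$, up to the next proper junction. By Theorem \ref{thm:key}(iii) we may assume that these stretches have at most $n^\varepsilon$ steps, for any fixed $\varepsilon>0$. Up to two incomplete stretches, the last sum is $\frac12\sum(b_j-b_i)$ over the visits to proper junctions. Here $i$ and $j$ are the entry and exit ports.

Let $T$ be the symmetric $4\times4$ matrix of transition probabilities between ports. Its eigenvalues are $1$, $1-4p$ and $-1+2p$. So $\varphi=(1+T)^{-1}b$ satisfies $|\varphi|\le C|b|/p$, and
\[
b_j-b_i=\big(\varphi_j-(T\varphi)_i\big)-\big(\varphi_i-(T\varphi)_j\big).
\]
The two brackets are forward and backward martingale increments. Each is $O(|b|/p)$ with probability $2p$, and $O(|b|)$ otherwise. As $Np\ge1$, Rosenthal's inequality \cite[Theorem 2.12]{HH} bounds the $L^q$ norms of their sums by $C_qn^{\varepsilon}\sqrt{N/p}\,\|g\|_q^*$. It remains to use $pm\ge n^{\theta/2}$.
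\end{proof}

\subsection{Variance bounds}

\begin{proposition}\label{prop:variance}
There exists $D\in(0,\infty)$ such that the following hold.
\begin{enumerate}
\item[(a)] In the stationary setting, $\|Y_n\|_2^2/n\to D|f|^2$. For all $q$, $\|Y_n\|_q\le C_q\sqrt n\,(\log 2n)^{C_q}$.
\item[(b)] In the localised setting, $\sup_{n,R}\|Y_n\|_2^2/n<\infty$, and $\limsup\|Y_n\|_2^2/n\le D\int|f|^2$ as $\min(n,R)\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $y_q(n)=\max_{k\le n}\|Y_k\|_q/\sqrt k$. Choose any $m\in[n^{1-\theta/2},n^{1-\theta/4}]$ and put $N=m\lfloor n/m\rfloor$. The difference between $Y_n$ and $\frac1m\sum_{t<N}Y_m\circ S^t$ is an average of sums of two integrals over at most $m$ steps. Lemmas \ref{lem:compare} and \ref{lem:LZ}, with $a=Y_m$, give
\begin{equation}\label{eq:mono}
\|Y_n\|_2/\sqrt n\le\|Y_m\|_2/\sqrt m+Cn^{-c}\big(y_2(m)+1\big).
\end{equation}
When we iterate, the successive values of $\log n$ decrease geometrically, so the errors are summable. Hence $y_2$ is bounded, uniformly in $R$. For $n\ge m_0^C$ the iteration can be made to end at a prescribed large $m_0$, and then
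\[
\|Y_n\|_2/\sqrt n\le\|Y_{m_0}\|_2/\sqrt{m_0}+Cm_0^{-c}.
\]
In the stationary setting this shows that $\|Y_n\|_2^2/n$ converges. The limit is a quadratic form in $f$ with the symmetries of the lattice, so it is $D|f|^2$. If $D$ were zero, the path through the origin would spend much more than $R^2$ steps in $\Lambda_R$ on average, contrary to Theorem \ref{thm:key}(i).

In the localised setting, let $R\to\infty$ with $m_0$ fixed. Then $\|Y_{m_0}\|_2^2$ tends to the integral over $x$ of its stationary value for the constant field $f(x)$. Letting $m_0\to\infty$ gives (b).

Finally, the same decomposition and Burkholder's inequality give $y_q(n)\le C_q(y_q(n^{1-\theta/4})+1)$. Iterating $O(\log\log n)$ times gives the $L^q$ bound.
\end{proof}

\begin{lemma}\label{lem:ergodic}
In the stationary setting, for each $m$, the time averages of $Y_m^2\circ S^t$ converge almost surely to $\langle Y_m^2\rangle$.
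\end{lemma}

\begin{proof}
By the ergodic theorem, the limit exists along both ends of every infinite path and is the same for the two ends. It depends only on the tail of an end. Since $\P$ is ergodic, it suffices to show that all paths of a configuration have the same limit.

Suppose that, with positive probability, two given edges lie on paths $\gamma,\gamma'$ whose limits are respectively below and above a number $v$. Remove the two edges. Split so that both ends of $\gamma$ point to infinity and both ends of $\gamma'$ point from infinity. Each matching then has one black and one white uncovered vertex.

Let $t=r/\delta_0$. With probability tending to one as $r\to\infty$, both matchings are $\delta_0$-flat in $\Lambda_{C_0t}$. Indeed, Proposition \ref{prop:GD}(a) applies to the original matchings, and $\gamma,\gamma'$ have vanishing density by Theorem \ref{thm:key}(i). Lemma \ref{lem:repair} then turns both into dimer covers by a finite change.

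Consider the finitely many ends of the paths affected. Among those with limit below $v$, there are two more pointing to infinity than from infinity. So some new path has different limits at its two ends. By Theorem \ref{thm:key}(iv) this event has positive probability, which is a contradiction.
\end{proof}

\subsection{An invariance principle}

Let $\mathsf B$ be Brownian motion with covariance $D\cdot\mathrm{Id}$ at time one.

\begin{proposition}\label{prop:BM}
In the stationary setting, $\|\max_{t\le n}|X_t-X_0|\|_q\le C_q\sqrt n$ for all $q$. Moreover, for the walk with $p=n^{\theta-1}$, the conditional law of $(n^{-1/2}(X_{nt}-X_0))_{t\le1}$ given $(\omega,\zeta_0)$ and the marks converges in probability to the law of $\mathsf B$.
\end{proposition}

\begin{proof}
\emph{Step 1: quadratic variation.} Fix a constant $f$, and put
\[
V^m_N=\frac1N\sum_{i<N/m}Y_m^2\circ S^{im},\qquad\bar V^m_N=\frac1m\sum_{u<m}V_N^m\circ S^u .
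\]
Let $m_0$ be large, and put $k_j=\lceil m_j^{\theta/100}\rceil$, $m_{j+1}=k_jm_j$ and $n_j=k_j^2m_j$. Consider the walk with parameter $n_j$. Apply Lemma \ref{lem:LZ} with $a=Y_{m_j}$ on each of the $k_j$ intervals of length $m_{j+1}$. By convexity and Proposition \ref{prop:variance}(a), on the clean event,
\[
Y_{m_{j+1}}^2\le\frac1{m_j}\sum_{u<m_j}\frac{M_u^2+M_u'^2}2+\mathcal R,\qquad\|\mathcal R\|_q^*\le C_q\,m_{j+1}m_j^{-c}.
\]
Given the past, the conditional mean of $M_u^2$ is at most that of $\sum_i\tilde a^2\circ S^{u+im_j}$. So the differences of these two quantities over successive intervals are supermartingale increments. By Burkholder's inequality, the positive part of their sum has $L^q$ norm at most $\sqrt{k_j}\,m_{j+1}(\log n_j)^{C_q}$. The same holds backwards in time for $M_u'$. By Lemma \ref{lem:compare},
\[
\big\|(V_{n_j}^{m_{j+1}}-\bar V^{m_j}_{n_j})_+\big\|_q\le C_qm_j^{-c}.
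\]
Cutting a longer interval into pieces of length $n_j$, we obtain, for $N\ge n_j^{1+\theta/8}$ and any $v$,
\begin{equation}\label{eq:QV}
\|(\bar V_N^{m_{j+1}}-v)_+\|_q\le\|(V_N^{m_{j+1}}-v)_+\|_q\le\|(\bar V_N^{m_j}-v)_+\|_q+C_qm_j^{-c}.
\end{equation}

For large $n$, choose $m=m_j$ in $[n^{1-\theta/2},n^{1-\theta/4}]$. Let $N$ be a multiple of $m$ with $N\sim tn$, where $0<t\le1$. Iterate \eqref{eq:QV} down to a fixed index $i$, with $v=D|f|^2$. By Lemma \ref{lem:ergodic}, $\bar V_N^{m_i}\to\|Y_{m_i}\|_2^2/m_i$, and this is close to $v$ for large $i$. Hence $\|(V_N^m-v)_+\|_q\to0$. Since $\langle V_N^m\rangle\to v$, we conclude that $V_N^m$ is bounded in every $L^q$ and tends to $v$ in $L^1$.

The same then holds under the walk for $\frac1N\sum_i\tilde a^2\circ S^{u+im}$, where $a=Y_m$. Indeed, the walk fails to be clean with probability $O(n^{-\theta})$, and all moments of this sum are bounded by powers of $\log n$.

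\emph{Step 2: moments.} By Burkholder's inequality and Step 1, $M_u$ and $M'_u$ have $L^q$ norm at most $C_q\sqrt n$. Here we also use that, for $q\ge1$, the sum of the conditional means of a non-negative adapted sequence is bounded in $L^q$ by $C_q$ times the norm of the sum of its terms. Lemmas \ref{lem:compare} and \ref{lem:LZ} give $\|Y_n\|_q\le C_q\sqrt n$. For $q>2$, dyadic chaining gives the maximal inequality and tightness.

\emph{Step 3: the limit.} By Lemma \ref{lem:LZ}, the average of the $2m$ variables $M_u,M'_u$ is within $o(\sqrt n)$ of $Y_N\one_{\rm clean}$ in $L^2$. The latter has squared norm $N(v+o(1))$, while each of the former has squared norm at most $N(v+o(1))$. It follows that $\|M_u-Y_N\one_{\rm clean}\|_2^*=o(\sqrt n)$ for all but $o(m)$ values of $u$.

It also follows that the conditional means subtracted in $M_u$ have $L^2$ norm $o(\sqrt m)$. So the quadratic variation of $M_u$, divided by $N$, tends to $v$. Its increments satisfy the Lindeberg condition by the $L^4$ bound.

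One value of $u$ serves for finitely many $f$ and $t$. The martingale central limit theorem \cite[Theorem 3.2]{HH} gives convergence of the finite-dimensional distributions. Its hypotheses remain true if the measure is multiplied by any uniformly bounded density which depends only on $(\omega,\zeta_0)$ and the marks. This gives the conditional statement.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:dipole}}

Put $\kappa=\lambda D/4$. Fix $f\in C_c^\infty$, and let $Y(\gamma)$ be the integral of $f(x/R)\cdot dx$ along a component $\gamma$, defined up to sign. By Theorem \ref{thm:key}(iv), the fluxes of the two samples satisfy
\begin{equation}\label{eq:signs}
B_R^1(f)-B_R^2(f)=R^{-d/2}\sum_\gamma\pm Y(\gamma),
\end{equation}
with independent uniform signs given $\omega$. Let $Q=R^{-d}\sum Y(\gamma)^2$, where the sum is over infinite paths. As $n\to\infty$, each such path has $2n-O(1)$ directed stretches of $n$ steps which contain all its visits to the support. Fatou's lemma and Proposition \ref{prop:variance}(b) give
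\begin{equation}\label{eq:upper}
\limsup_{R\to\infty}\E Q\le2\kappa\|f\|_2^2 .
\end{equation}

\begin{lemma}\label{lem:loops}
We have $\E\sum_{\text{loops}}Y(\gamma)^2=o(R^d)$.
\end{lemma}
\begin{proof}
A loop of length $n$ has $|Y(\gamma)|\le Cn^2/R$, so loops of bounded length contribute $o(R^d)$.

Consider the loops with length in $[n,2n)$. By Theorem \ref{thm:key}(iii), up to a negligible multiple of $R^d$, we may assume that each has at least $cn^{1-\alpha/2}$ junctions shared with infinite paths. Flipping one of them changes probabilities by a bounded factor. It inserts the loop into an infinite path, as a stretch of between $cn$ and $2n$ steps which returns to the junction. It changes the integral by $O(1)$, and only if the junction is near the support.

By Theorem \ref{thm:key}(ii), at most $Cn^{1-\alpha}$ among any $n$ consecutive steps start such a stretch. By shift invariance, the contribution of these loops is at most
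\[
CR^d\,n^{\alpha/2-1}\Big(1+n^{-\alpha}\big\langle\max_{k\le4n}Y_k^2\big\rangle\Big)\le CR^dn^{-\alpha/2}(\log n)^2 .
\]
The last inequality follows from Proposition \ref{prop:variance}(b) and dyadic chaining. The bound is summable over dyadic $n$.
\end{proof}

\begin{proposition}\label{prop:Q}
If $\operatorname{div}f=0$, then $Q\to2\kappa\|f\|_2^2$ in $L^1$, and $R^{-d}\max_\gamma Y(\gamma)^2\to0$ in probability.
\end{proposition}

\begin{proof}
Put $n=R^2$. By Proposition \ref{prop:BM}, the stretches of $n$ steps which start outside $\Lambda_{FR}$ and reach the support have $\langle\cdot\rangle$-measure $O(F^{-1})$. We use this throughout to restrict the starting point.

\emph{Step 1: the line integral as a function of the rescaled path.} Let $m=\varepsilon n$. Define
\[
a=Y_m-\tfrac12\big(f(X_0/R)+f(X_m/R)\big)\cdot(X_m-X_0)
\]
if the stretch has diameter at most $\varepsilon^{1/4}R$, and $a=0$ otherwise. This functional is odd.

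Cut $\R^d$ into cells of side $\varepsilon^{1/4}$. For a cell with centre $z$, let $f_z$ be $f-f(z)$ times a smooth cutoff equal to one on the tripled cell. Suppose that the stretch has small diameter and $X_0/R$ is in this cell. Then $Y_m$ is $f(z)\cdot(X_m-X_0)$ plus the line integral of $f_z$. Since $\sum_z\|f_z\|_2^2\le C\sqrt\varepsilon$, Proposition \ref{prop:variance} gives $\|a\|_2^2\le C\sqrt\varepsilon\,m$ for large $R$.

By Lemmas \ref{lem:compare} and \ref{lem:LZ}, the sum $\frac1m\sum_{t<n-m}a\circ S^t$ has norm at most $C\varepsilon^{1/4}R$. Thus, up to an error which vanishes in measure as $R\to\infty$ and then $\varepsilon\to0$, the variable $Y_n/R$ is an average of trapezoidal sums of mesh $\varepsilon$. This average is a continuous function of the rescaled path.

For Brownian motion started at $x$, the trapezoidal sums converge to the Stratonovich integral. Since $\operatorname{div}f=0$, this equals the It\^o integral
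\[
I_x=\int_0^1f(x+\mathsf B_t)\cdot d\mathsf B_t,\qquad EI_x=0,\qquad\int EI_x^2\,dx=D\|f\|_2^2 .
\]

\emph{Step 2: a truncated sum.} For $s>0$ define, summing over infinite paths,
\[
Q_s=2s^{-2}R^{2-d}\sum_\gamma\big(1-\cos(sY(\gamma)/R)\big)\le Q,\qquad\Phi=\min\big((2\kappa\|f\|_2^2-Q_s)_+,1\big).
\]
Let $Y_-$ be the integral over the entire past of $\zeta_0$. Telescoping along each path in blocks of $n$ steps gives
\begin{equation}\label{eq:telescope}
\E[\Phi Q_s]=\lambda s^{-2}\operatorname{Re}\big\langle\Phi\,e^{isY_-/R}\,(1-e^{isY_n/R})\big\rangle .
\end{equation}
The flips in Lemma \ref{lem:compare} do not change $Y_-$. They change $Q_s$ by at most $Cs^{-2}R^{2-d}n^{2\theta}=o(1)$. So we may replace the path by the walk in $Y_n$. By Proposition \ref{prop:BM} and Step 1, we may then replace $1-e^{isY_n/R}$ by $E(1-e^{isI_x})$ with $x=X_0/R$. The total error is $o(1)$ as $R\to\infty$. Moreover,
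\[
E(1-e^{isI_x})=\tfrac12s^2EI_x^2+O(s^3E|I_x|^3),
\]
and both moments decay rapidly in $x$.

\emph{Step 3: $Y_-/R$ is tight.} Put $U(\gamma)=\frac1n\sum_t|Y_n\circ S^t|$, summing along the whole path. Then $|Y_-|$ is at most $U(\gamma)$ plus an average of moduli of integrals over fewer than $n$ steps. The latter has norm $O(R)$.

We have $\langle|Y_n|\rangle\le CR$, so the expected number of paths with $U(\gamma)>MR$ is at most $CR^{d-2}/M$. By Theorem \ref{thm:key}(i) and the Cauchy--Schwarz inequality, these paths have on average at most $C_FR^dM^{-1/2}$ steps in $\Lambda_{FR}$.

\emph{Step 4.} We let $R\to\infty$ and then $s\to0$ in \eqref{eq:telescope}. By Step 3, the factor $e^{isY_-/R}$ can be replaced by one. By ergodicity, the density of steps in any macroscopic region converges to $\lambda$. Therefore
\[
\E\big[\Phi\,(Q_s-2\kappa\|f\|_2^2)\big]\longrightarrow0 .
\]
By the choice of $\Phi$, this implies $\E(2\kappa\|f\|_2^2-Q_s)_+\to0$. Together with $Q\ge Q_s$ and \eqref{eq:upper}, it gives both $Q\to2\kappa\|f\|_2^2$ in $L^1$ and $\E(Q-Q_s)\to0$. A path with $|Y(\gamma)|\ge4R/s$ contributes at least $\frac12R^{-d}Y(\gamma)^2$ to $Q-Q_s$. Since $d>2$, the last assertion follows.
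\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The variable $B_R(f)$ is centred. By \eqref{eq:signs}, \eqref{eq:upper} and Lemma \ref{lem:loops},
\begin{equation}\label{eq:L2}
\limsup_{R\to\infty}\mu\big(B_R(f)^2\big)\le\kappa\|f\|_2^2\qquad\text{for all }f\in C_c^\infty .
\end{equation}

Suppose first that $\operatorname{div}f=0$. Proposition \ref{prop:Q} shows that the second moment converges to the right side of \eqref{eq:L2}. With Lindeberg's theorem, it also shows that \eqref{eq:signs} converges to a centred Gaussian variable of variance $2\kappa\|f\|_2^2$. The two fluxes in \eqref{eq:signs} are independent and identically distributed. By Cram\'er's decomposition theorem, every subsequential limit of $B_R(f)$ is therefore Gaussian with variance $\kappa\|f\|_2^2$. It is centred by \eqref{eq:L2}.

If $f=\nabla\varphi$ with $\varphi\in C_c^\infty$, then $B_R(f)=0$, because every vertex is covered exactly once. Sums of such gradients and of divergence-free test functions are dense in $L^2(\R^d,\R^d)$. The general case thus follows from \eqref{eq:L2}.
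\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dipole}]
By polarisation, the limit is $\kappa\int f\cdot\Pi g$. We have $(\Pi g)_i=g_i+\sum_j\partial_i\partial_j(G*g_j)$, where $G(x)=|x|^{2-d}/((d-2)s_d)$. For $x\ne0$,
\[
\partial_i\partial_jG(x)=\frac{d\,x_ix_j-|x|^2\delta_{ij}}{s_d\,|x|^{d+2}} .\qedhere
\]
\end{proof}

\end{document}
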